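\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A resonance below the critical charge]{Existence of a resonance for two-electron atoms below the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state of a two-electron atom reaches the ionization threshold at a critical nuclear charge $Z_c<1$. It is shown that for $Z$ slightly below $Z_c$ this state becomes a resonance, whose width is nonzero and asymptotic to a Gamow factor. Consequently the ground state energy is smooth but not analytic at $Z_c$. This disproves Stillinger's conjecture that the state survives as an embedded eigenvalue. The proof carries over to a three-body threshold the method by which exponentially accurate quasimodes are turned into scattering poles.
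\end{abstract}

\maketitle

\section{Introduction}

The two-electron atom is the simplest Coulomb system in which binding is lost at a positive value of the nuclear charge $Z$. After a change of scale its Hamiltonian is $Z^2(H_\beta-\frac12)$, where $\beta=1/Z$ and
\[
H_\beta=-\frac12\Delta_{x_1}-\frac12\Delta_{x_2}-\frac1{r_1}-\frac1{r_2}+\frac{\beta}{r_{12}}+\frac12,\qquad r_j=|x_j|,\quad r_{12}=|x_1-x_2|.
\]
Throughout, $H_\beta$ acts on the space $\cH\subset L^2(\R^6)$ of functions invariant under exchange and under simultaneous rotations of $x_1,x_2$. This is the sector containing the ground state. For $\beta\geq0$ the essential spectrum is $[0,\infty)$, and the bottom $E(\beta)$ of the spectrum is negative exactly when $\beta$ is less than a critical value $\beta_c=1/Z_c$. It is known that $1<\beta_c\leq2$ \cite{bethe,lieb}, and numerically $\beta_c=1.09766\ldots$ \cite{ebmd}.

An old question asks what becomes of the ground state when $\beta$ passes $\beta_c$. It arose from the $1/Z$ expansion $E(\beta)=\sum E_n\beta^n$, which converges for small $\beta$ \cite{kato}. In 1966 Stillinger \cite{stillinger} estimated the radius of convergence to be about $1.118$, which exceeds $\beta_c$. He conjectured that the ground state persists for a range of $\beta>\beta_c$ as an eigenvalue embedded in the continuum. Reinhardt \cite{reinhardt} argued instead that the singularity should lie at $\beta_c$ itself. His view is supported by the high order computations of Baker--Freund--Hill--Morgan \cite{bfhm} and by numerical complex scaling \cite{dubau}, although Stillinger's picture has been taken up again in \cite{turbiner}.

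The closest rigorous result is due to M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and Simon \cite{hhs}, who proved that $0$ is an eigenvalue of $H_{\beta_c}$. Extensions, and decay estimates for the eigenfunction, are found in \cite{bfls,gridnev,hjl}. These works do not go past the critical coupling. The perturbation theory of threshold states in \cite{jn,ks} does not cover a many-body threshold with a Coulomb tail. To the author's knowledge, neither of the two predictions above has been proved.

In a different context, Gannot \cite{gannot} showed that Kerr--AdS black holes have quasinormal frequencies exponentially close to the real axis, building on Tang--Zworski \cite{tz} and Stefanov \cite{stefanov}. His method glues model resolvents together to obtain a determinant and an a priori bound below the real axis. The maximum principle then converts that bound, together with exponentially accurate approximate solutions at real frequencies, into a pole. Here the same scheme is applied at the ionization threshold.

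Let $\psi>0$ be the normalized solution of $H_{\beta_c}\psi=0$, and let $\varphi(x)=\pi^{-1/2}e^{-|x|}$. With $K_1$ the modified Bessel function, set
\begin{equation}\label{eq:constants}
\begin{gathered}
q_c=\beta_c-1,\qquad \kappa=\la\psi,r_{12}^{-1}\psi\ra,\qquad b=\pi q_c\sqrt{2/\kappa},\\
A=\lim_{r_2\to\infty}\frac{\sqrt{4\pi}\,r_2\int\varphi(x_1)\psi(x_1,x_2)\,dx_1}{\sqrt{8q_cr_2}\,K_1(\sqrt{8q_cr_2})}.
\end{gathered}
\end{equation}

\begin{theo}[Main Theorem]\label{theo:main}
The limit $A$ exists and $0<A<\infty$. There are $\delta_0,\alpha>0$ such that the following hold whenever $\eps=\beta-\beta_c>0$ is sufficiently small.
\begin{enumerate}\itemsep4pt
\item $H_\beta$ has no eigenvalue in $(-\infty,\delta_0)$.
\item $H_\beta$ has exactly one resonance $z(\beta)$ in $\{0<|z|<\delta_0,\ -\alpha\leq\arg z\leq0\}$, and it is simple.
\item As $\eps\to0$,
\[
\Re z(\beta)=\kappa\eps+O(\eps^2),\qquad \Im z(\beta)=-\big(2\pi q_cA^2+o(1)\big)\,e^{-b/\sqrt\eps}.
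\]
\item $z(\beta)$ is the analytic continuation of $E(\beta)$ around $\beta_c$ through $\{\Im\beta>0\}$.
\end{enumerate}
\end{theo}

The nature of the singularity of the ground state energy can be read off from this result.

\begin{theo}\label{theo:series}
The function $E$ is $C^\infty$ on $[0,\beta_c]$, and its left derivatives at $\beta_c$ satisfy
\begin{equation}\label{eq:largeorder}
\frac{E^{(n)}(\beta_c)}{n!}\sim-4q_cA^2\,\frac{(2n-1)!}{b^{2n}},\qquad n\to\infty.
\end{equation}
In particular $E$ is not analytic at $\beta_c$, and the $1/Z$ expansion has radius of convergence at most $\beta_c$. More precisely, the sequence $E_n\beta_c^n\exp(n^\gamma)$ is unbounded for every $\gamma>1/3$.
\end{theo}

\begin{rem}
(1) The last assertion shows that a law $E_n\approx Cn^{p}e^{-c\sqrt n}\beta_c^{-n}$, of the kind fitted to the computed coefficients in \cite{bfhm}, cannot hold asymptotically.

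(2) It is not proved here that the radius of convergence equals $\beta_c$. That would require excluding complex singularities in $\{|\beta|<\beta_c\}$. Atoms with more electrons are not treated either. The positivity of $\psi$, which is what makes the width nonzero, is not available for them.
\end{rem}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:series}}

The argument rests on Propositions \ref{prop:apriori}, \ref{prop:negative} and \ref{prop:real} below. The first is proved in Section \ref{sect:apriori} and the third in Section \ref{sect:real}. Three features distinguish the problem from the one in \cite{gannot}.
\begin{enumerate}\itemsep4pt
\item The small parameter is the distance to a branch point of the resolvent. The a priori bound must therefore hold uniformly in a sector with vertex at the threshold. This is possible because the escaping electron sees the repulsive potential $(\beta-1)/r$.
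\item The determinant comes from a perturbation of rank one. The maximum principle can be applied to it directly, in the coupling constant as well as in the energy, and then gives asymptotics in addition to existence.
\item Real poles cannot be excluded by unique continuation, since embedded eigenvalues are not ruled out by any general theorem. The flux carried by the approximate solutions has to be computed.
\end{enumerate}

\subsection{Resonances}

The following known facts will be used. The operator $H_{\beta_c}\geq0$ has $0$ as an eigenvalue \cite{hhs}. Being the bottom of the spectrum, this eigenvalue is simple and has a positive eigenfunction $\psi$ \cite[Section XIII.12]{rs}.

The dilations $x\mapsto e^\theta x$ produce the holomorphic family
\[
H_\beta(\theta)=-\tfrac12e^{-2\theta}\Delta+e^{-\theta}\big(-r_1^{-1}-r_2^{-1}+\beta r_{12}^{-1}\big)+\tfrac12
\]
with domain $H^2\cap\cH$. Let $\beta>0$ and $\theta=i\vartheta$, with $\vartheta>0$ small. By the Balslev--Combes theorem \cite{bc}, \cite[Section XIII.10]{rs}, the essential spectrum of $H_\beta(\theta)$ consists of the rays $\tau+e^{-2i\vartheta}[0,\infty)$. Here $\tau$ runs over the thresholds $\frac12-\frac1{2n^2}$, $n\geq1$, and $\frac12$. The remaining spectrum is discrete. Its real points are the eigenvalues of $H_\beta$ other than thresholds, and its nonreal points are by definition the resonances.

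\subsection{The determinant}

Let $\Phi=\varphi\otimes\varphi$ and $c_0=\la\Phi,\psi\ra>0$, and define
\[
\widetilde H_\beta=H_\beta+\la\Phi,\cdot\ra\Phi .
\]
The operator $\widetilde H_{\beta_c}\geq0$ has trivial kernel. Indeed, an element of the kernel is a multiple of $\psi$ which is orthogonal to $\Phi$. For real $\beta$ and $\Im z>0$, put
\[
u=(\widetilde H_\beta-z)^{-1}\Phi,\qquad m(z,\beta)=\la\Phi,u\ra,\qquad D(z,\beta)=1-m(z,\beta).
\]
Then $D$ is the determinant of $(H_\beta-z)(\widetilde H_\beta-z)^{-1}$, and
\begin{equation}\label{eq:quasimode}
(H_\beta-z)u=D(z,\beta)\,\Phi .
\end{equation}
Given $\vartheta,\delta>0$, write
\[
\cS=\{0<|z|<\delta,\ -\vartheta/2<\arg z<\pi+\vartheta/2\},\qquad \cD=\{\beta\in\mathbb C:|\beta-\beta_c|<\delta\}.
\]

\begin{prop}\label{prop:apriori}
There are $\vartheta,\delta>0$ such that $m$ extends to a bounded holomorphic function on $\cS\times\cD$. For real $\beta\in\cD$, the eigenvalues of $H_\beta(i\vartheta)$ in $\cS$ are the zeros of $D(\cdot,\beta)$, with multiplicities.
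\end{prop}

On the negative axis, self-adjointness gives more precise information.

\begin{prop}\label{prop:negative}
At the point $(z,\beta)=(-t,\beta_c)$, as $t\downarrow0$,
\[
m\to1,\qquad \partial_zm\to c_0^{-2},\qquad \partial_\beta m\to-\kappa c_0^{-2}.
\]
\end{prop}

\begin{proof}
Since $\Phi=c_0^{-1}\widetilde H_{\beta_c}\psi$ and $\widetilde H_{\beta_c}$ has trivial kernel, the spectral theorem shows that $u=(\widetilde H_{\beta_c}+t)^{-1}\Phi$ tends to $\psi/c_0$ in the graph norm, hence in $H^2$. It remains to note that $\partial_zm=\|u\|^2$ and $\partial_\beta m=-\la u,r_{12}^{-1}u\ra$.
\end{proof}

The last ingredient concerns positive energies.

\begin{prop}\label{prop:real}
The limit $A$ in \eqref{eq:constants} exists and $0<A<\infty$. For real $\beta$ and $\lambda>0$, as $(\lambda,\beta)\to(0,\beta_c)$,
\[
\Im m(\lambda,\beta)=\big(2\pi q_cA^2c_0^{-2}+o(1)\big)\exp\Big(-\frac{2\pi(\beta-1)}{\sqrt{2\lambda}}\Big).
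\]
\end{prop}

By \eqref{eq:quasimode}, at a real energy where $\Re D$ vanishes, the boundary value of $u$ solves the Schr\"odinger equation up to an exponentially small error. It plays the part of the quasimode. The maximum principle is used in the following form.

\begin{lem}\label{lem:max}
Let $f$ be hol\-o\-mor\-phic in a disk of radius $R$ with real center $\zeta_0$. Suppose that $|f|\leq M_1$ in the disk and $|f|\leq M_0\leq M_1$ on its real diameter. Then $|f(\zeta)|\leq M_0^{1/3}M_1^{2/3}$ for $|\zeta-\zeta_0|\leq R/2$.
\end{lem}

\begin{proof}
The function $\log|f|$ is subharmonic in each half-disk. Seen from such a point $\zeta$, the diameter has harmonic measure at least $1-\frac4\pi\arctan\frac12>\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\eps=\beta-\beta_c$ be complex, and put $m^*(z,\beta)=\overline{m(\bar z,\bar\beta)}$. For real $\beta$ the function $m$ is real on the negative axis. Hence $m=m^*$ near $(-\delta,0)$, first for real $\beta$ and then by analyticity for all $\beta\in\cD$.

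Both functions are also defined for $|\arg z|<\vartheta/2$, where we set $f=m-m^*$. This difference is bounded, by Proposition \ref{prop:apriori}. For real arguments it equals $2i\Im m$, so after decreasing $\delta$ it is $O(e^{-1/(C\sqrt\lambda)})$ by Proposition \ref{prop:real}. Apply Lemma \ref{lem:max} first in $\beta$, and then in $z$ on the disks with center $\lambda>0$ and radius $\lambda\sin(\vartheta/2)$. The result is
\begin{equation}\label{eq:jump}
|f(z,\beta)|\leq Ce^{-1/(C\sqrt{|z|})}\qquad\text{for }|\arg z|\leq\vartheta/8,\quad |z|,|\eps|\leq\delta/2 .
\end{equation}

Let $L$ be the segment from $0$ to $\frac\delta2e^{-i\vartheta/8}$. Taking $m$ above $L$ and $m^*$ below it defines a bounded holomorphic function on $\{|z|<\delta/2\}\setminus L$, with jump $f$ across $L$. By Cauchy's formula, on the sector
\[
\cS'=\{0<|z|<\delta/4,\ -\vartheta/16\leq\arg z\leq\pi+\vartheta/16\}
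\]
one has
\[
m(z,\beta)=\frac1{2\pi i}\int_L\frac{f(\zeta,\beta)}{\zeta-z}\,d\zeta+m_1(z,\beta),
\]
where $m_1$ is holomorphic for $|z|,|\eps|<\delta/2$. For $z\in\cS'$ and $\zeta\in L$ we have $|\zeta-z|\geq|\zeta|/C$. Thus \eqref{eq:jump} shows that all derivatives of $m$ are bounded for $z\in\cS'$, $|\eps|\leq\delta/4$, and have limits as $z\to0$. Proposition \ref{prop:negative} now gives
\begin{equation}\label{eq:taylor}
D=-c_0^{-2}(z-\kappa\eps)+O(|z|^2+|\eps|^2),\qquad \partial_zD=-c_0^{-2}+O(|z|+|\eps|).
\end{equation}

Fix a small $\delta_0>0$, and let $\eps\neq0$ be small with $-\vartheta/32\leq\arg\eps\leq\pi+\vartheta/32$. By \eqref{eq:taylor}, every zero of $D(\cdot,\beta)$ in $\cS'\cap\{|z|<\delta_0\}$ has the form $\kappa\eps+O(\eps^2)$. Apply Rouch\'e's theorem on a disk about $\kappa\eps$ whose radius is a small multiple of $|\eps|$. It shows that there is exactly one such zero $z(\beta)$, which is simple and hence holomorphic in $\beta$. For $\eps<0$ this zero is $E(\beta)$, by Proposition \ref{prop:apriori}. This proves (4).

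Now let $\eps>0$ and $\lambda=\Re z(\beta)=\kappa\eps+O(\eps^2)$. Integrating $\partial_zD$ from $\lambda$ to $z(\beta)$ yields
\[
0=D(\lambda,\beta)-i\big(c_0^{-2}+O(\eps)\big)\Im z(\beta).
\]
The imaginary part of this identity reads $\Im z(\beta)=-(c_0^2+O(\eps))\Im m(\lambda,\beta)$. Since
\[
2\pi(\beta-1)/\sqrt{2\lambda}=b/\sqrt\eps+O(\sqrt\eps),
\]
Proposition \ref{prop:real} gives (3). In particular $z(\beta)$ is not real. Hence (2) holds with $\alpha=\vartheta/16$, and there is no eigenvalue in $(0,\delta_0)$. There is none in $(-\infty,0]$ either, because $H_\beta=H_{\beta_c}+\eps r_{12}^{-1}$ and $H_{\beta_c}\geq0$.
\end{proof}

Theorem \ref{theo:series} follows from a dispersion relation, as in the theory of the anharmonic oscillator and the Stark effect \cite{harrell}.

\begin{proof}[Proof of Theorem \ref{theo:series}]
On $[0,\beta_c)$ the eigenvalue $E$ is isolated and simple, hence real analytic. By the preceding proof and Schwarz reflection, $E(\beta_c+\eps)$ extends to a bounded holomorphic function on a slit disk $\{|\eps|\leq\rho\}\setminus[0,\rho]$. Its jump across the slit is $2i\Im z$. Therefore
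\[
E(\beta_c+\eps)=\frac1\pi\int_0^\rho\frac{\Im z(\beta_c+t)}{t-\eps}\,dt+h(\eps),
\]
with $h$ holomorphic for $|\eps|<\rho$. By part (3) of Theorem \ref{theo:main} the right side is smooth on $(-\rho,0]$, and its $n$th Taylor coefficient at $0$ is
\[
\frac1\pi\int_0^\rho\Im z(\beta_c+t)\,t^{-n-1}\,dt+O(C^n).
\]
Now $\int_0^\infty e^{-b/\sqrt t}\,t^{-n-1}dt=2(2n-1)!\,b^{-2n}$, and the part of this integral over $t\geq t_0$ is $O(t_0^{-n})$ for each $t_0>0$. This proves \eqref{eq:largeorder}.

Finally, suppose that $|E_N|\leq C\beta_c^{-N}\exp(-N^\gamma)$ for some $\gamma\in(1/3,1)$. The series then represents $E$ on $[0,\beta_c]$ and may be differentiated term by term there. This gives
\[
\frac{|E^{(n)}(\beta_c)|}{n!}\leq\frac{C}{n!}\sum_NN^ne^{-N^\gamma}\leq C_1^{\,n}(n!)^{1/\gamma-1},
\]
which contradicts \eqref{eq:largeorder} because $1/\gamma-1<2$.
\end{proof}

\section{A priori bounds on the determinant}\label{sect:apriori}

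To prove Proposition \ref{prop:apriori}, the resolvent of $\widetilde H_\beta(\theta)$ is assembled from two model inverses. One handles the closed channels, where there is a spectral gap. The other is the resolvent of the radial Coulomb operator seen by the escaping electron. In this section $(z,\beta,\theta)$ ranges over a small complex neighborhood of $(0,\beta_c,0)$, and all estimates are uniform there. Pairings $(\cdot,\cdot)$ are bilinear, and $f\otimes g$, as an operator, means $(g,\cdot)f$.

\subsection{Eliminating the closed channels}

Let $\varphi_\theta(x)=e^{3\theta/2}\varphi(e^\theta x)$, so that $(\varphi_\theta,\varphi_\theta)=1$. Let $\Pi_j$ be the projection $\varphi_\theta\otimes\varphi_\theta$ acting in the variable $x_j$, and let $X$ be the exchange of $x_1$ and $x_2$. Define $\iota:L^2(\R_+)\to L^2(\R^6)$ by
\[
\iota F=\varphi_\theta(x_1)\,\frac{F(r_2)}{\sqrt{4\pi}\,r_2}.
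\]
Let $\iota^t$ be its transpose, and put $\chi(r)=\sqrt{4\pi}\,r\varphi_\theta(r)$. The dilate of $\Phi$ is $\iota\chi$, and it is again denoted by $\Phi$. Writing $H=H_\beta(\theta)$, the dilate of $\widetilde H_\beta$ is $\widetilde H=H+\Phi\otimes\Phi$. One checks that
\begin{equation}\label{eq:algebra}
\iota^t\iota=I,\qquad \iota^tX\iota=\chi\otimes\chi,\qquad \Pi_2\iota=\Phi\otimes\chi,\qquad \iota^t\Pi_2=\chi\otimes\Phi .
\end{equation}
With $q=\beta-1$, set
\[
T=-\tfrac12e^{-2\theta}\partial_r^2+e^{-\theta}q/r,\qquad W=e^{-\theta}\beta\,(r_{12}^{-1}-r_2^{-1}),
\]
where $T$ has domain $H^2\cap H^1_0(\R_+)$. Since $\varphi$ is the hydrogen ground state, with energy $-1/2$,
\begin{equation}\label{eq:intertwine}
\iota^tH=T\iota^t+\iota^tW,\qquad H\iota=\iota T+W\iota .
\end{equation}

The second eigenvalue of hydrogen is $-1/8$. For $\theta=0$ and $\beta\geq0$ it follows that
\[
H^+:=H+\Pi_1+\Pi_2\geq-\tfrac18-\tfrac18+\tfrac12=\tfrac14
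\]
on all of $L^2(\R^6)$. Hence $R^+=(H^+-z)^{-1}:L^2\to H^2$ is holomorphic in $(z,\beta,\theta)$ near $(0,\beta_c,0)$. Define
\[
J=(1+X)\iota,\qquad \cV=\chi\otimes\chi+\iota^tWR^+(J-\Phi\otimes\chi),\qquad s=\chi-\iota^tWR^+\Phi .
\]

\begin{lem}\label{lem:reduction}
Let $c\in\mathbb C$. The map $u\mapsto F=\iota^tu$ is a bijection from the solutions $u\in H^2\cap\cH$ of $(\widetilde H-z)u=c\Phi$ to the solutions $F\in H^2\cap H^1_0$ of
\begin{equation}\label{eq:reduced}
(T-z+\cV)F=cs .
\end{equation}
Its inverse is given by
\begin{equation}\label{eq:recover}
u=R^+\big(JF-(\chi,F)\Phi+c\Phi\big).
\end{equation}
\end{lem}

\begin{proof}
If $u\in\cH$ and $F=\iota^tu$, then $(\Pi_1+\Pi_2)u=JF$ and $(\Phi,u)=(\chi,F)$. So the equation for $u$ is equivalent to \eqref{eq:recover}. Applying $\iota^t$ to that equation and using \eqref{eq:intertwine} gives
\begin{equation}\label{eq:projected}
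(T-z+\chi\otimes\chi)F+\iota^tWu=c\chi .
\end{equation}
After substituting \eqref{eq:recover}, this is \eqref{eq:reduced}.

Conversely, let $F$ solve \eqref{eq:reduced} and define $u\in H^2\cap\cH$ by \eqref{eq:recover}, so that \eqref{eq:projected} holds. Put $F_1=\iota^tu$. Applying $\iota^t(H^+-z)$ to \eqref{eq:recover} and using \eqref{eq:algebra},
\[
(T+1-z+\chi\otimes\chi)F_1+\iota^tWu=F+c\chi .
\]
Subtracting \eqref{eq:projected} gives $(T+1-z+\chi\otimes\chi)(F_1-F)=0$. This operator is invertible, since it is at least $1$ at $(0,\beta_c,0)$. Hence $F_1=F$.
\end{proof}

The operator $\cV$ is nonlocal, but only weakly so. Let $1_n$ be the indicator function of $\{n\leq r<n+1\}$, where on $\R^6$ the variable $r$ means $r_2$. An operator $B$ is said to have \emph{order $-p$} if, for some $C,a>0$,
\[
\|1_nB1_{n'}\|_{L^2\to L^2}\leq C\la n\ra^{-p}e^{-a|n-n'|}.
\]
Orders add under composition.

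\begin{lem}\label{lem:local}
The operator $\cV$ has order $-4$, and $\|1_ns\|\leq Ce^{-an}$ for some $a>0$.
\end{lem}

\begin{proof}
The Combes--Thomas argument \cite{ct} is used. Let $\rho$ be a real function on $\R^6$ whose first and second derivatives are $O(a)$. Conjugation by $e^\rho$ changes $H^+$ by $O(a)$ as an operator $H^2\to L^2$; for the $\Pi_j$ this follows from the exponential decay of $\varphi_\theta$. Hence $e^\rho R^+e^{-\rho}:L^2\to H^2$ is bounded when $a$ is small. The same applies to $K=(T+1-z)^{-1}$ on $\R_+$.

Since $|W|\leq Cr_1/(r_{12}r_2)$,
\begin{equation}\label{eq:dipole}
\big\|e^{r_1/2}\varphi_\theta(x_1)W\big\|_{L^2(dx_1)}\leq Cr_2^{-1}\la r_2\ra^{-1}.
\end{equation}
Take $\rho=a\la\la r_2\ra-n'\ra$, and absorb the singularity at $r_2=0$ by Hardy's inequality. It follows that $K$ has order $0$, and that $\iota^tWR^+$ and $W\iota K$ have order $-2$. This already gives the estimate for $s$, and shows that the terms of $\cV$ containing $\chi$ have every order.

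By Newton's theorem, $\iota^tW\iota$ is multiplication by
\[
e^{-\theta}\beta\int_{r_1>r}\varphi_\theta^2\,(r_1^{-1}-r^{-1})\,dx_1=O(e^{-r}/r).
\]
Thus $\iota^tW\iota K$ has every order. From $(H^+-z)\iota=\iota(T+1-z)+W\iota+\Phi\otimes\chi$ one obtains
\[
\iota^tWR^+\iota=\iota^tW\iota K-(\iota^tWR^+)\big(W\iota K+(\Phi\otimes\chi)K\big),
\]
and the right side has order $-4$.

It remains to treat the exchange term. Take $\rho=a(\la x_2\ra-\la x_1\ra)$. Then $e^\rho X\iota\,e^{ar}$ is bounded on $L^2$. By \eqref{eq:dipole}, $e^{ar}\iota^tWe^{-\rho}$ is bounded from $H^2$ to $L^2$. Hence $\|1_n\iota^tWR^+X\iota1_{n'}\|\leq Ce^{-a(n+n')}$.
\end{proof}

Write $L^{2,p}=\la r\ra^{-p}L^2(\R_+)$. By Lemma \ref{lem:local} and the Schur test, $\cV:L^{2,-1}\to L^{2,3}$ is uniformly bounded. It depends holomorphically on the parameters, as does $s\in L^{2,3}$.

\subsection{Inversion at the threshold}

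Let $\cX$ be the completion of $C_c^\infty(0,\infty)$ in the norm
\[
\|F\|_\cX^2=\|F'\|^2+\|r^{-1/2}F\|^2 .
\]
The embedding $\cX\subset L^{2,-1}$ is compact, and $L^{2,1}\subset\cX^*$. Therefore $\cV:\cX\to\cX^*$ is compact.

\begin{lem}\label{lem:threshold}
At $(z,\beta,\theta)=(0,\beta_c,0)$ the operator $T+\cV:\cX\to\cX^*$ is invertible.
\end{lem}

\begin{proof}
Since $q_c>0$, the operator $T:\cX\to\cX^*$ is an isomorphism, so it suffices to prove injectivity. Suppose that $F\in\cX$ and $TF=-\cV F=:g\in L^{2,3}$. Pair this equation with $w^2\bar F$, where $w=(1+\min(r,R))^{1/2}$. Then
\[
q_c\int\frac{w^2|F|^2}{r}\,dr\leq\frac12\int(w')^2|F|^2\,dr+\int w^2|F||g|\,dr .
\]
The right side is bounded independently of $R$. Thus $F\in L^2$, and then $F\in H^2\cap H^1_0$ by the equation and Hardy's inequality. By Lemma \ref{lem:reduction}, $F=\iota^tu$ with $u$ in the kernel of $\widetilde H_{\beta_c}$. Hence $F=0$.
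\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By Lemma \ref{lem:threshold} and norm continuity in $\theta$, one can fix $\theta=i\vartheta$, with $\vartheta>0$ small, so that $T+\cV:\cX\to\cX^*$ is still invertible at $(z,\beta)=(0,\beta_c)$. Choose $\delta$ so small that $|\arg q|\leq\vartheta/4$ on $\cD$.

For $z\in\cS\cup\{0\}$, the three numbers $e^{-2i\vartheta}$, $e^{-i\vartheta}q$ and $-z$ lie in a sector of opening at most $\pi-\vartheta/4$. Consequently
\[
\big|(\bar F,(T-z)F)\big|\geq C^{-1}\big(\|F\|_\cX^2+|z|\,\|F\|^2\big).
\]
By the Lax--Milgram lemma, $G(z,\beta)=(T-z)^{-1}:\cX^*\to\cX$ is uniformly bounded. For $z\neq0$ it is holomorphic and maps $L^2$ to $H^2\cap H^1_0$.

Moreover $G(z,\beta)\to G(0,\beta_c)$ strongly as $(z,\beta)\to(0,\beta_c)$. To see this, let $g=T|_{\beta=\beta_c}F$ with $F\in C_c^\infty(0,\infty)$. Such $g$ are dense in $\cX^*$, and
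\[
G(z,\beta)g=F+G(z,\beta)\big(zF-e^{-\theta}(\beta-\beta_c)F/r\big)\to F .
\]
Since $\cV$ is compact and norm continuous, $I+G\cV$ converges in norm on $\cX$ to an invertible operator. After decreasing $\delta$, the function
\[
F=(I+G\cV)^{-1}Gs
\]
is therefore bounded and holomorphic on $\cS\times\cD$, with values in $\cX$. Hence $(\chi,F)$ is bounded and holomorphic as well.

Let $\beta$ be real and $z\in\cS$. By Lemma \ref{lem:reduction}, $\widetilde H-z$ is injective. By the Balslev--Combes theorem it is Fredholm of index zero. It is thus invertible, and
\[
(\Phi,(\widetilde H-z)^{-1}\Phi)=(\chi,F).
\]
For large negative $z$ the left side is holomorphic in $\theta$ and constant for real $\theta$. By meromorphic continuation in $z$, it equals $m(z,\beta)$ when $\Im z>0$. This provides the extension of $m$. Finally, $1-(\chi,F)$ is the determinant of $(H-z)(\widetilde H-z)^{-1}$. Its zeros are the eigenvalues of $H$, with multiplicities, by the Weinstein--Aronszajn formula \cite[Section IV.6]{kato}.
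\end{proof}

\section{The determinant on the real axis}\label{sect:real}

It remains to prove Proposition \ref{prop:real}. From now on $\theta=0$, $\beta$ is real, and $\lambda=k^2/2\geq0$. The reduced equation will be solved in a space weighted by the modulus of the outgoing Coulomb wave. This weight has exactly the size of the solution throughout the barrier, so the exponentially small flux is obtained with a relative error $o(1)$.

\subsection{Coulomb waves}

For $k>0$ let $\eta=q/k$. The outgoing solution of $(T-\lambda)w=0$ with $w(0)=1$ is a Whittaker function \cite[Sections 13.16, 33.2]{dlmf}, namely
\begin{equation}\label{eq:w}
w(r)=e^{ikr}\int_0^\infty e^{-t}\,(1-2ikr/t)^{-i\eta}\,dt .
\end{equation}
The integrand is bounded by $e^{-t}$. As $(\lambda,\beta)\to(0,\beta_c)$, it follows that $w$ converges locally uniformly on $[0,\infty)$, and with its derivative on $(0,\infty)$, to
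\[
w_0(r)=\int_0^\infty e^{-t-2q_cr/t}\,dt=\sqrt{8q_cr}\,K_1(\sqrt{8q_cr}).
\]
As $r\to\infty$, formula \eqref{eq:w} gives $|w|^2\to e^{-\pi\eta}|\Gamma(1+i\eta)|^2$ and $w'/w\to ik$. The constant Wronskian of $\bar w$ and $w$ is therefore the Gamow factor
\begin{equation}\label{eq:gamow}
j:=\Im(\bar ww')=\frac{2\pi q}{e^{2\pi q/k}-1}.
\end{equation}
In particular $w$ has no zeros.

The solution with $y(0)=0$ and $y'(0)=1$ is $y=w\int_0^rw^{-2}$. It is real, and $\Im w=jy$. For fixed $\lambda>0$, the resolvent $(T-\lambda-i\tau)^{-1}$ converges in norm $L^{2,1}\to L^{2,-1}$, as $\tau\downarrow0$, to the operator $G_\lambda$ with kernel
\begin{equation}\label{eq:green}
G_\lambda(r,r')=2\,y(\min(r,r'))\,w(\max(r,r')).
\end{equation}
This is the usual limiting absorption principle for the radial Coulomb operator. At $(0,\beta_c)$, define $y_0$ and $G_0$ by the same formulas with $w_0$ in place of $w$.

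The integral representation in the next proof goes back to Prosser--Biedenharn \cite{pb}.

\begin{lem}\label{lem:modulus}
The function $M=|w|$ is decreasing and $|y|M\leq r$. Given $a>0$, there is $C>0$ such that, for $(\lambda,\beta)$ close to $(0,\beta_c)$,
\begin{equation}\label{eq:slow}
M(r')/M(r)\leq Ce^{a|r-r'|/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $k>0$. Products of two solutions of $w''=(2q/r-k^2)w$ satisfy
\begin{equation}\label{eq:third}
N'''+4k^2N'-8qN'/r+4qN/r^2=0 .
\end{equation}
Let $Q$ be the solution of
\[
\big(t(t^2+4k^2)Q'\big)'=8qtQ'+4qQ
\]
which is analytic at $t=0$ with $Q(0)=1$. It grows at most polynomially, since $t=\infty$ is a regular singular point. One has $Q'(0)=q/k^2>0$ and
\begin{equation}\label{eq:volterra}
t(t^2+4k^2)Q'(t)=\int_0^t\big(8q\tau Q'(\tau)+4qQ(\tau)\big)\,d\tau ,
\end{equation}
so $Q'$ cannot have a first zero. Thus $Q'>0$ on $[0,\infty)$.

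The Laplace transform of \eqref{eq:volterra} says that
\[
N(r)=1+\int_0^\infty e^{-rt}Q'(t)\,dt
\]
solves \eqref{eq:third}. Hence $N$ is a linear combination of $|w|^2$, $w^2$ and $\bar w^2$. The last two oscillate at infinity while $N\to1$, so $N$ is a multiple of $|w|^2$. It follows that $M$ is decreasing, and that $\log M$ is convex by the Cauchy--Schwarz inequality. Both properties pass to the limit $w_0$. Monotonicity gives $|y|\leq M\int_0^rM^{-2}\leq r/M$.

Since $w_0'/w_0\to0$ at infinity, one can fix $R$ with $|w_0'/w_0|(R)<a/2$. For nearby parameters $|M'/M|\leq a/2$ at $R$, and hence on $[R,\infty)$ by convexity. On $[0,R]$ the function $M$ is bounded above and below. This proves \eqref{eq:slow}.
\end{proof}

\subsection{Outgoing solutions}

In the next lemma $\cV$ and $s$ are evaluated at $z=\lambda$.

\begin{lem}\label{lem:outgoing}
For $\lambda>0$ and $(\lambda,\beta)$ close to $(0,\beta_c)$, the operator $I+G_\lambda\cV$ is invertible on $L^{2,-1}$. Let $F=(I+G_\lambda\cV)^{-1}G_\lambda s$ and $g=s-\cV F$. The limit $A$ in \eqref{eq:constants} exists and is finite, and
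\[
2\int_0^\infty yg\,dr\to A/c_0\qquad\text{as }(\lambda,\beta)\to(0,\beta_c).
\]
\end{lem}

\begin{proof}
Put $\widehat G=M^{-1}G_\lambda M$, $\widehat\cV=M^{-1}\cV M$ and $\hat s=s/M$. All limits below are taken as $(\lambda,\beta)\to(0,\beta_c)$, and limiting objects carry the subscript $0$.

By Lemma \ref{lem:modulus}, the kernel of $\widehat G$ is bounded by $2\min(r,r')$, and it converges pointwise. Hence $\widehat G\to\widehat G_0$ in the Hilbert--Schmidt norm of operators $L^{2,2}\to L^{2,-1}$. By Lemma \ref{lem:local} and \eqref{eq:slow},
\[
\la n\ra^2\,\|1_n\widehat\cV1_{n'}\|\,\la n'\ra\leq C\la n\ra^{-1}e^{-a|n-n'|/4}.
\]
The right side is square summable in $(n,n')$, and each block $1_n\widehat\cV1_{n'}$ converges in norm. Therefore $\widehat\cV\to\widehat\cV_0$ in norm $L^{2,-1}\to L^{2,2}$. Similarly $\hat s\to\hat s_0$ in $L^{2,2}$.

Suppose that $v\in L^{2,-1}$ solves $(I+\widehat G_0\widehat\cV_0)v=c\,\widehat G_0\hat s_0$ for some $c\in\mathbb C$, and put $F=w_0v$. Then $F\in L^2$ because $w_0$ decays rapidly, and $F=O(r)$ at $0$ by the kernel bound. Also $(T+\cV)F=cs$, so $F\in H^2\cap H^1_0$. Since $\widetilde H_{\beta_c}\psi=c_0\Phi$, Lemmas \ref{lem:reduction} and \ref{lem:threshold} imply
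\begin{equation}\label{eq:identify}
F=c\,\iota^t\psi/c_0 .
\end{equation}
The case $c=0$ shows that $I+\widehat G_0\widehat\cV_0$ is injective, and hence invertible by compactness. Consequently $I+\widehat G\widehat\cV$ is invertible for nearby parameters. For fixed $\lambda>0$ the function $M$ is bounded above and below, so $I+G_\lambda\cV$ is invertible as well.

By \eqref{eq:identify} with $c=1$, the function $F/M$ tends in $L^{2,-1}$ to $F_0/w_0$, where $F_0=\iota^t\psi/c_0$. It follows that $g/M\to g_0/w_0$ in $L^{2,2}$. Since $|yM|\leq r$, dominated convergence gives $yM\to y_0w_0$ in $L^{2,-2}$. Thus $\int yg\to\int y_0g_0$.

Finally, $F_0=G_0g_0$ means that
\[
\frac{F_0(r)}{w_0(r)}=2\int_0^ry_0g_0+2\,\frac{y_0(r)}{w_0(r)}\int_r^\infty w_0g_0 .
\]
The last term is bounded by $2r\int_r^\infty|g_0/w_0|=O(r^{-1/2})$. So $F_0/w_0$ has the finite limit $2\int y_0g_0$, and by definition this limit is $A/c_0$.
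\end{proof}

\subsection{Positivity of the tail}

Lower bounds of the following kind, obtained by averaging over the inner electron, are classical; compare \cite{hhs,ls}. A proof is included because the exact rate is needed.

\begin{lem}\label{lem:positive}
The constant $A$ is positive.
\end{lem}

\begin{proof}
First, $\log\psi$ is globally Lipschitz. Following \cite{hhos}, write $\psi=e^\gamma\psi_1$ with $\gamma=-r_1-r_2+\beta_cr_{12}/2$. Then
\[
\Delta\psi_1+2\nabla\gamma\cdot\nabla\psi_1+(|\nabla\gamma|^2-1)\psi_1=0 .
\]
The coefficients are bounded. Harnack's inequality and the interior gradient estimate therefore give $|\nabla\psi_1|\leq C\psi_1$ on $\R^6$.

Write $\psi=\varphi(x_1)e^\Lambda$, so that $\nabla\Lambda$ is bounded. In the sense of distributions, the equation for $\psi$ reads
\[
-\tfrac12\varphi^{-2}\nabla_{x_1}\cdot(\varphi^2\nabla_{x_1}\Lambda)-\tfrac12\Delta_{x_2}\Lambda-\tfrac12|\nabla\Lambda|^2-r_2^{-1}+\beta_cr_{12}^{-1}=0 .
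\]
Integrate against the probability measure $\varphi(x_1)^2dx_1$, and let $\ell(x_2)=\int\varphi^2\Lambda\,dx_1$. This is a radial function. The first term drops out. Moreover $\int\varphi^2|\nabla\Lambda|^2dx_1\geq|\nabla\ell|^2$, and $\int\varphi^2r_{12}^{-1}dx_1\leq r_2^{-1}$ by Newton's theorem. Hence
\[
\Delta\ell+|\nabla\ell|^2\leq2q_c/r .
\]
In other words, $p=re^\ell>0$ satisfies $p''\leq2q_cp/r$.

Choose $c>0$ with $p(1)=cw_0(1)$. The function $p-cw_0$ is concave wherever it is negative, it vanishes at $r=1$, and its lower limit at infinity is nonnegative. It is therefore nonnegative on $[1,\infty)$. By Jensen's inequality,
\[
r\int\varphi\psi\,dx_1=r\int\varphi^2e^\Lambda\,dx_1\geq p(r)\geq cw_0(r),\qquad r\geq1,
\]
and so $A\geq\sqrt{4\pi}\,c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:real}]
The assertions about $A$ are contained in Lemmas \ref{lem:outgoing} and \ref{lem:positive}. Fix $(\lambda,\beta)$ as in Lemma \ref{lem:outgoing}, and let $z=\lambda+i\tau$ with $\tau\downarrow0$. Put
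\[
u=(\widetilde H_\beta-z)^{-1}\Phi,\qquad F_\tau=\iota^tu,\qquad g_\tau=(T-z)F_\tau .
\]
By Lemma \ref{lem:reduction}, $g_\tau=s-\cV F_\tau$. The limiting absorption principle and the invertibility of $I+G_\lambda\cV$ show that $F_\tau\to F$ in $L^{2,-1}$ and $g_\tau\to g$ in $L^{2,3}$. By \eqref{eq:green} and $\Im w=jy$, the imaginary part of the kernel of $G_\lambda$ is $2jy(r)y(r')$. Hence
\begin{equation}\label{eq:flux}
\tau\|F_\tau\|^2=\Im\la g_\tau,(T-z)^{-1}g_\tau\ra\to2j\,\Big|\int_0^\infty yg\,dr\Big|^2 .
\end{equation}

Next, \eqref{eq:algebra}, \eqref{eq:intertwine} and \eqref{eq:recover} give
\[
(H^+-z)(u-JF_\tau)=-Jg_\tau-(1+X)W\iota F_\tau+\big(1-3(\chi,F_\tau)\big)\Phi .
\]
The right side is bounded in $L^2$ as $\tau\downarrow0$. For the middle term this follows from \eqref{eq:dipole} and Hardy's inequality, since the equation for $F_\tau$ keeps it bounded in $H^1(0,1)$. Thus $\|u-JF_\tau\|=O(1)$. In addition,
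\[
\|JF_\tau\|^2=2\|F_\tau\|^2+2|(\chi,F_\tau)|^2 .
\]
Since $\Im m(z,\beta)=\tau\|u\|^2$, it follows from \eqref{eq:flux} that
\[
\Im m(\lambda,\beta)=\lim_{\tau\downarrow0}2\tau\|F_\tau\|^2=j\,\Big|2\int_0^\infty yg\,dr\Big|^2 .
\]
The proposition now follows from \eqref{eq:gamow} and Lemma \ref{lem:outgoing}.
\end{proof}

\end{document}
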